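\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\HH{\mathcal{H}}
\def\AAA{\mathcal{A}}
\def\SSS{\mathcal{S}}
\def\DD{\mathcal{D}}
\def\Xb{\overline{X}}
\def\ob{\overline{\omega}}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\Hm{H_{\mathrm{mid}}}
\newcommand{\wn}[1]{\|#1\|_{*}}

\begin{document}
\title{Witten Deformation without Tameness\\
-- {\Large $L^2$ Hodge Theorem and $tt^*$ Geometry}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hodge theory and index theory for the Witten Laplacian of a Landau-Ginzburg model have rested on tameness conditions, which keep the essential spectrum away from zero. We remove these conditions. For every polynomial on $\C^n$, and more generally every regular function on a smooth affine variety, we prove that the space of $L^2$ harmonic forms of the Witten Laplacian is isomorphic to the image of the compactly supported twisted de Rham cohomology in the twisted de Rham cohomology. The critical locus may be singular, noncompact or empty. In particular the $L^2$ index is always finite, and up to sign it is the rank of the intersection form on thimbles. We also prove that the $L^2$ metric on the ground states is independent of the K\"ahler metric, within a natural class, and that it satisfies the $tt^*$ equations in algebraic families.
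\end{abstract}

\section{Introduction}
\subsection{Overview}

Witten's deformation \cite{Wi} replaces the exterior derivative by $d+dh\wedge$. When $h$ is the real part of a holomorphic function $f$ on a noncompact K\"ahler manifold $X$, the pair $(X,f)$ is a Landau-Ginzburg model. The Laplacian $\Box_f$ of the deformed complex is its Hamiltonian, and the $L^2$ harmonic forms are its ground states. The B-model of Cecotti and Vafa \cite{CV} is built on the space of ground states and its $L^2$ metric.

The Hodge theory of $\Box_f$ was developed by Klimek-Lesniewski \cite{KL}, Fan \cite{Fa}, Li-Wen \cite{LW} and Dai-Yan \cite{DY1}. Index theorems were proved by Fan-Fang \cite{FF} and Dai-Yan \cite{DY2}, and Tang-Yan \cite{TY1,TY2} have established the Calabi-Yau/Landau-Ginzburg correspondence in genus zero and one for smooth hypersurfaces. All of this work assumes that $f$ is tame: outside a compact set, $|\nabla f|$ stays away from zero and controls the higher derivatives of $f$. This excludes every superpotential with a flat direction, such as $z_1z_2z_3$ or the equation of a singular projective hypersurface. It also excludes polynomials with critical points at infinity.

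Without tameness the continuous spectrum can reach zero, as it does for $z_1^2$ on $\C^2$. Ground states are then bound states at threshold. The heat operator is not of trace class, and it is not even clear that $\ker\Box_f$ is finite dimensional. Bound states at threshold have been studied in particular models, notably matrix quantum mechanics \cite{SS,OA}, and there are criteria for their existence \cite{PR}. We know of no earlier count for a general superpotential.

In this paper we determine the ground states, together with their $L^2$ metric, for every regular function on a smooth affine variety. The answer has the same shape as the conjectures of Sen and Vafa-Witten for the undeformed Laplacian of hyperk\"ahler moduli spaces; see \cite{SeSe,HHM,DR}. The results of \cite{HHM,DR} use a detailed model of the geometry at infinity. No such model is at hand for the valleys of an arbitrary polynomial, and our proof does not look at them.

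The starting point is a Hardy inequality of Donnelly-Fefferman type \cite{DF}, valid outside the middle degree, whose constant does not involve $f$. We use it twice. In degrees $n\pm1$ it transplants a ground state to a large pseudoconvex domain. In degree $n-2$ it shows that a change of the K\"ahler metric deep inside this domain has almost no effect near the boundary. We can therefore replace the given metric by one which is close to a smooth metric on a compactification, where $f$ has poles and the spectrum is discrete. The Hodge-Riemann form keeps track of the norm throughout. The use of auxiliary complete metrics with uniform estimates goes back to Ohsawa's work on isolated singularities \cite{Oh}.

\subsection{Notations and Assumptions}

Throughout, $X\subset\C^N$ is a smooth connected closed subvariety of dimension $n\geq1$, $f$ is any regular function on $X$, and $h=\operatorname{Re}f$. Forms are real, except in Section \ref{sec:tt}. We put
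\[ d_f=d+dh\wedge,\qquad \Box_f=(d_f+d_f^*)^2, \]
and write $\HH^k(X,f)$ for the space of $L^2$ forms of degree $k$ killed by $\Box_f$. Let $J$ act on $(p,q)$-forms by $i^{p-q}$, and let $d^c=J^{-1}dJ$. Let $r=e+|z|^2$, and let $\omega_E$ be the Euclidean K\"ahler form restricted to $X$.

\begin{defn}\label{adm}
A K\"ahler form on $X$ is \emph{admissible} if it equals $dd^c\Phi(\varphi)$ for smooth functions $\varphi:X\to[1,\infty)$ and $\Phi:[1,\infty)\to\R$ such that, for some constant $C$,
\begin{enumerate}
\item $C^{-1}\log r\leq\varphi\leq C\log r$;
\item $r^{-C}\omega_E\leq dd^c\varphi\leq r^C\omega_E$ and $|d\varphi|_{\omega_E}\leq r^C$;
\item $\Phi'>0$ and $(Cy)^{-1}\leq\Phi''(y)/\Phi'(y)\leq C$ for all $y\geq 1$.
\end{enumerate}
\end{defn}

The metric induced by any closed embedding is admissible: take $\varphi=\log r$ and $\Phi$ a multiple of $e^y$. So is the flat metric on $(\C^*)^n$: take $\varphi=(1+\sum\log^2|z_j|)^{1/2}$ and $\Phi$ a multiple of $y^2$. Admissible metrics are complete, since $|d\varphi|^2\leq1/\Phi''(\varphi)$ makes $\sqrt\varphi$ Lipschitz. They need not have bounded geometry.

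A \emph{Schwartz form} is a form on $X$ which extends smoothly to a smooth projective compactification and vanishes to infinite order along the boundary. This does not depend on the compactification. Let $\SSS$ be the space of Schwartz forms. They are $L^2$ for every admissible metric.

\begin{defn}
Set $H^k_c(X,f)=H^k(\SSS,d_f)$ and $H^k(X,f)=H_c^{2n-k}(X,-f)^*$. A $d_f$-closed $k$-form $\alpha$ which is $L^2$, or has polynomial growth, defines a class $[\alpha]\in H^k(X,f)$ by $\beta\mapsto\int_X\alpha\wedge\beta$. The \emph{middle cohomology} is
\[ \Hm^n(X,f)=\operatorname{Im}\big(H^n_c(X,f)\to H^n(X,f)\big). \]
\end{defn}

These are the usual twisted cohomology groups. Multiplication by $e^{i\operatorname{Im}f}$ identifies the complexified Schwartz complexes of $d+df\wedge$ and $d_f$. By \cite{Hi,HR,FSY}, $H^k(X,f)\otimes\C$ is then the cohomology of the algebraic complex $(\Omega^\bullet(X),d+df\wedge)$. Moreover, for $c\gg0$,
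\begin{equation}\label{betti}
H^n_c(X,\pm f)\cong H_n(X,\{\pm h\geq c\};\R),
\end{equation}
and under these isomorphisms the pairing $\int\beta\wedge\beta'$ is, up to sign, the intersection pairing. We use these facts only in Corollary \ref{cor:index} and in the examples.

\subsection{Main Results}

\begin{thm}[$L^2$ Hodge theorem]\label{main}
Let $X$ carry an admissible metric, and let $f$ be any regular function on $X$. Then $\HH^k(X,f)=0$ for $k\neq n$, and $\alpha\mapsto[\alpha]$ is an isomorphism
\[ \HH^n(X,f)\cong\Hm^n(X,f). \]
The inner product which $\Hm^n(X,f)$ inherits from $L^2$ is the same for all admissible metrics.
\end{thm}

Combining this with \eqref{betti} gives the index.

\begin{cor}[Index formula]\label{cor:index}
For every $T>0$ the kernel of $\Box_{Tf}$ is finite dimensional, and for $c\gg0$,
\[ \sum_k(-1)^k\dim\HH^k(X,Tf)=(-1)^n\operatorname{rank}\Big(H_n(X,\{h\geq c\})\times H_n(X,\{h\leq-c\})\to\mathbb Z\Big). \]
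\end{cor}

Our second theorem says that the ground states carry the structure predicted in \cite{CV}, whether or not there is a spectral gap.

\begin{thm}[$tt^*$ equations]\label{tt}
Let $S$ be a smooth irreducible variety, $F$ a regular function on $X\times S$, and $f_u=F(\cdot,u)$. Over a dense Zariski open subset of $S$, the spaces $\Hm^n(X,f_u)\otimes\C$ form a flat bundle with Gauss-Manin connection $\nabla$, and the $L^2$ metric of Theorem \ref{main} is smooth. Write $\nabla=\nabla^0+\theta+\theta^*$, where $\nabla^0$ is unitary and $\theta$ is an endomorphism-valued $(1,0)$-form. Then
\[ \nabla^0+\zeta^{-1}\theta+\zeta\theta^* \]
is flat for every $\zeta\in\C^*$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item The vanishing statement follows the argument of \cite{Gr,JZ,Hit}. That every class in $\Hm^n$ has a harmonic representative follows as in \cite{An,SeSe}. The substance of Theorem \ref{main} is that there are no other harmonic forms, and the identification of the metric.
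\item For tame families, Theorem \ref{tt} is due to Cecotti-Vafa \cite{CV} and Fan \cite{Fa}. Solutions of the $tt^*$ equations are also produced by the theory of twistor $D$-modules \cite{Sa,Mo}. The point here is that the $L^2$ metric of the actual ground states is a solution.
\item The integral in the index formula of \cite{DY2} converges for every polynomial on $\C^n$, but it need not equal the index. Section \ref{sec:ex} gives examples, including a polynomial with no critical point and exactly one ground state.
\item Some condition on the metric is necessary. The Taub-NUT metric on $\C^2$ is complete and K\"ahler, and it has a nonzero $L^2$ harmonic form with $f=0$; see \cite{HHM}.
\end{enumerate}
\end{rem}

\section{Hardy Inequality for Witten Laplacian}

In this section we collect the consequences of the K\"ahler identities. None of the constants depends on $f$.

\subsection{K\"ahler Identities}

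Let $L=\omega\wedge$ and $\Lambda=L^*$ on a K\"ahler manifold of dimension $n$. For a real function $\psi$ put $D_\psi=d+d\psi\wedge$ and $D^c_\psi=d^c-d^c\psi\wedge$, with Laplacians $\Delta_\psi$ and $\Delta^c_\psi$. Then
\[ [\Lambda,D_\psi]=-(D^c_\psi)^*,\qquad[\Lambda,D^c_\psi]=D_\psi^*,\qquad D_\psi D^c_\psi+D^c_\psi D_\psi=-2\,dd^c\psi\wedge. \]
The first two identities follow from the case $\psi=0$ by taking commutators with $\psi$. Substituting them into the Laplacians gives
\begin{equation}\label{bkn}
\Delta_\psi=\Delta^c_\psi+2[dd^c\psi\wedge,\Lambda].
\end{equation}
From now on we abbreviate
\[ D=D_h=d_f,\qquad D^c=D^c_h=J^{-1}d_{-f}J,\qquad \DD=D+D^*,\qquad\Box=\Box_f. \]
Since $dd^ch=0$, the operators $D$ and $D^c$ anticommute and have the same Laplacian $\Box$. It commutes with $D,D^c,L,\Lambda$, and
\begin{equation}\label{star}
\Box=D\Lambda D^c-D^c\Lambda D-DD^c\Lambda-\Lambda DD^c.
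\end{equation}

If the metric is complete, $\DD$ and $\Box$ are essentially self-adjoint on the space $\Omega_c$ of compactly supported forms \cite{Ch}. Hence $L^2$ harmonic forms are killed by $D$, $D^c$ and their adjoints. A $D$-closed $L^2$ form differs from its harmonic projection by an element of $\overline{D\Omega_c}$. The same holds for $D^c$, with the same projection.

For $n$-forms we define the Hodge-Riemann form
\[ Q(u,v)=(-1)^{n(n+1)/2}\int u\wedge Jv. \]
It is symmetric and does not depend on the metric. By Weil's formula for the Hodge star, $Q(u,v)=(u,\Sigma v)_{L^2}$, where $\Sigma$ acts by $(-1)^j$ on $L^j(\text{primitive forms})$. So $|Q(u,v)|\leq\|u\|\|v\|$, and $Q(u,v)=(u,v)_{L^2}$ when $v$ is primitive. The operator $\Sigma$ commutes with $\Box$. Stokes' theorem gives, for forms of suitable degrees,
\begin{equation}\label{stokes}
\int Du\wedge Jv=\pm\int u\wedge JD^cv,\qquad\int D^cu\wedge Jv=\pm\int u\wedge JDv.
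\end{equation}
Note that the class of a $D$-closed $n$-form $\alpha$ in $H^n(X,f)$ is given by the numbers $Q(\alpha,\beta)$, where $\beta\in\SSS$ and $D^c\beta=0$.

\begin{prop}\label{vanish}
For an admissible metric, $\HH^k(X,f)=0$ if $k\neq n$.
\end{prop}
\begin{proof}
Fix, for the rest of the paper, a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R=\chi(\varphi/R)$. We have $\omega=d\vartheta$ with $\vartheta=\Phi'(\varphi)d^c\varphi$. Since $|d\varphi|^2\leq1/\Phi''$, condition 3 of Definition \ref{adm} bounds $|d\chi_R||\vartheta|$ uniformly in $R$. If $\alpha$ is harmonic, so is $L\alpha$, and therefore
\[ 0=(L\alpha,D(\chi_R\vartheta\wedge\alpha))=(L\alpha,\chi_RL\alpha)+(L\alpha,d\chi_R\wedge\vartheta\wedge\alpha). \]
Letting $R\to\infty$ gives $L\alpha=0$. This applies also to $\Lambda\alpha$, so $(k-n)\alpha=[L,\Lambda]\alpha=0$.
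\end{proof}

\subsection{The Inequality}

Let $\tau$ be a smooth strictly plurisubharmonic exhaustion of $X$, and let $B=\{\tau<b\}$. Give $B$ the K\"ahler form $dd^c\Psi(\tau)$, where
\begin{equation}\label{kappa}
\Psi'>0,\qquad\frac{\Psi''}{\Psi'}\geq\frac1{b-\tau}.
\end{equation}
The natural length scale of this metric is $\ell=(b-\tau)\sqrt{\Psi''(\tau)}$.

\begin{lem}\label{hardy}
We have $|d\tau|\leq(b-\tau)/\ell$. For every $u\in\Omega_c(B)$ of degree $k\neq n$,
\[ \|u/\ell\|\leq2\|\DD u\|. \]
\end{lem}
\begin{proof}
The K\"ahler form is $\Psi'dd^c\tau+\Psi''d\tau\wedge d^c\tau$, so $p=\Psi''|d\tau|^2$ lies in $[0,1]$. This is the first claim. Let $\psi=-\log(b-\tau)$, so that $|d\psi|\leq1/\ell$. The form $dd^c\psi$ has the eigenvalue $\lambda_2=((b-\tau)\Psi')^{-1}$ with multiplicity $n-1$. Its remaining eigenvalue is $\lambda_1=(1-p)\lambda_2+p\ell^{-2}$. By \eqref{kappa},
\[ \ell^{-2}\leq\lambda_1\leq\lambda_2. \]
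The eigenvalues of $[dd^c\psi\wedge,\Lambda]$ on $k$-forms are of the form $(k-n)\lambda_2+j(\lambda_2-\lambda_1)$ with $j\in\{-1,0,1\}$. Thus $\pm[dd^c\psi\wedge,\Lambda]\geq\ell^{-2}$, where $\pm$ is the sign of $k-n$. Now apply \eqref{bkn} to the function $h\pm\psi/2$:
\[ \|u/\ell\|^2\leq(\Delta_{h\pm\psi/2}u,u)\leq2\|\DD u\|^2+\tfrac12\|u/\ell\|^2.\qedhere \]
\end{proof}

\begin{cor}\label{green}
Suppose that $\ell$ and $1/\ell$ are bounded on $B$. Then $B$ is complete, $\Box$ has a bounded inverse $G$ in degrees other than $n$, and $L^2$ harmonic $n$-forms are primitive. If $\Pi$ is the harmonic projection, then
\[ \|\DD Gv\|\leq2\|\ell v\|\quad(\deg v\neq n),\qquad\|u-\Pi u\|\leq2\|\ell\,\DD u\|\quad(u\in\Omega^n_c). \]
\end{cor}
\begin{proof}
The exhaustion $-\log(b-\tau)$ has bounded gradient, so $B$ is complete. Lemma \ref{hardy} then extends to the domain of $\DD$ and gives the inverse $G$. If $u$ is a harmonic $n$-form, $Lu$ is harmonic of degree $n+2$, hence zero. Next,
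\[ \|\DD Gv\|^2=(v,Gv)\leq\|\ell v\|\,\|Gv/\ell\|\leq2\|\ell v\|\,\|\DD Gv\|. \]
Finally $u-\Pi u=\DD G\DD u$, and $\DD u$ has components only in degrees $n\pm1$.
\end{proof}

\section{Hodge Theory on a Compactification}\label{sec:cpt}

We now construct a model with discrete spectrum, and locate the middle cohomology inside its kernel.

By Hironaka's theorem, blowing up the projective closure of $X$ along centers at infinity gives a smooth projective variety $\Xb\supset X$ with the following properties. The boundary is a simple normal crossing divisor $\bigcup Z_j$, and $f$ extends to a morphism $\Xb\to\mathbb P^1$. Some divisor $\sum c_jZ_j$ with all $c_j>0$ is ample: take a large multiple of the hyperplane at infinity minus a suitable exceptional divisor. Choose Hermitian norms for the defining sections $s_j$ of the $Z_j$ so that
\[ t_j=-\log|s_j|^2\geq1,\qquad\rho=\sum c_jt_j,\qquad\ob=dd^c\rho \]
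with $\ob$ a K\"ahler form on $\Xb$. By the \L ojasiewicz inequality, $\rho$ is comparable to $\log r$, the forms $\ob$ and $\omega_E$ are comparable up to powers of $r$, and $|d\rho|$ has polynomial growth. In this section the metric is $\ob$.

Let $P=f^{-1}(\infty)$. We call the components $Z_j\not\subset P$ \emph{horizontal}. Near a point of $P$ there are coordinates in which the boundary is a union of coordinate hyperplanes and
\begin{equation}\label{mono}
f=z_1^{-m_1}\cdots z_p^{-m_p},\qquad m_j\geq1.
\end{equation}
Let $\AAA$ be the space of smooth forms on $\Xb$ which vanish to infinite order along $P$. It is preserved by $D,D^c,L$ and their adjoints.

\begin{prop}\label{cpt}
The kernel $\overline\HH$ of $\Box$ on $\AAA$ is finite dimensional. Let $\Pi$ be the orthogonal projection onto it. There is an operator $G:\AAA\to\AAA$, commuting with $D,D^c,L,\Lambda$, such that $G\Pi=\Pi G=0$ and $\Box G=G\Box=1-\Pi$. For $u\perp\overline\HH$ we have $\|u\|_{H^1}^2\leq C(\Box u,u)$. The same statements hold on every intersection of horizontal components.
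\end{prop}
\begin{proof}
In the coordinates \eqref{mono}, $|dh|^2$ is comparable to $|f|^2\sum_{j\leq p}|z_j|^{-2}$, while $|\nabla^2h|\leq C|f|\sum_{j\leq p}|z_j|^{-2}$. The Weitzenb\"ock formula therefore gives, for $u$ with compact support in $\Xb\setminus P$,
\begin{equation}\label{coer}
(\Box u,u)\geq\|\nabla u\|^2+\tfrac12\big\||dh|u\big\|^2-C\|u\|^2.
\end{equation}
So the Friedrichs extension has compact resolvent. Its domain contains $\AAA$.

Suppose that $u$ is in the domain and $\Box u\in\AAA$. Put $g=\min\{(1+|f|^2)^m,j\}$. Then
\[ \|\DD(gu)\|^2=(\Box u,g^2u)+\big\||dg|u\big\|^2. \]
Near $P$ we have $|dh|\to\infty$ and $|d\log g|=o(|dh|)$, uniformly in $j$. Hence \eqref{coer} bounds $\|gu\|$ independently of $j$, and $|f|^mu\in L^2$ for all $m$. Now $|f|\geq c/\operatorname{dist}(\cdot,P)$, and the coefficients of $\Box$ and their derivatives grow at most like powers of $1/\operatorname{dist}(\cdot,P)$. Interior elliptic estimates give $u\in\AAA$.

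Thus the kernel lies in $\AAA$ and the Green operator preserves $\AAA$. The commutation relations follow from those of $\Box$, and the $H^1$ estimate follows from \eqref{coer}. On an intersection of horizontal components, $f$ still has the form \eqref{mono} near $P$, so the same proof applies.
\end{proof}

By \eqref{star}, every $u\in\AAA$ satisfies
\begin{equation}\label{dec}
u-\Pi u=D\Lambda GD^cu-D^c\Lambda GDu-DD^c\Lambda Gu-\Lambda GDD^cu.
\end{equation}
In particular we have the $DD^c$-lemma: if $Du=D^cu=0$ and $\Pi u=0$, then $u\in DD^c\AAA$. Write $\Pi_Z$ for the harmonic projection on a horizontal component $Z$, and set
\[ K=\{k\in\overline\HH^n:\ \Pi_Z(k|_Z)=0\text{ for every horizontal }Z\}. \]

\begin{prop}\label{K}
The elements of $K$ are primitive, and $k\mapsto[k]$ is an isomorphism $K\cong\Hm^n(X,f)$.
\end{prop}
\begin{proof}
We first show that each $k\in K$ is cohomologous in $(\AAA,D)$ to a Schwartz form. This is Deligne's weight argument \cite{De}, in the form given by the $dd^c$-lemma \cite{DGMS}.

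Let $Z^{(p)}$ be the disjoint union of the $p$-fold intersections of horizontal components, with $Z^{(0)}=\Xb$, and let $\delta$ be the alternating sum of restrictions. Let $\AAA_0\subset\AAA$ consist of the forms whose pullback to every horizontal component vanishes. The sequence
\[ 0\to\AAA_0\to\AAA(Z^{(0)})\xrightarrow{\delta}\AAA(Z^{(1)})\xrightarrow{\delta}\cdots \]
is exact, by inclusion-exclusion in coordinates and a partition of unity. The $DD^c$-lemma gives $\delta k=Dk_1$ with $k_1$ in the image of $D^c$. Then $\delta k_1$ is $D$-closed and $D^c$-exact, so $\delta k_1=Dk_2$ with $k_2$ in the image of $D^c$, and so on. With suitable signs, $(k,k_1,k_2,\dots)$ is a cocycle of the double complex. By exactness, $k$ is cohomologous to an element of $\AAA_0$.

Next, the inclusion $\SSS\subset\AAA_0$ is a quasi-isomorphism. Indeed, both are complexes of global sections of fine sheaves on $\Xb$, and these sheaves agree away from the horizontal components. Consider a point on a horizontal component $\{w=0\}$. We may assume that $h$ does not depend on the coordinate $w$: on $P$ this follows from \eqref{mono}, and off $P$ we conjugate by $e^h$. The homotopy operator of the contraction $w\mapsto\lambda w$, $0\leq\lambda\leq1$, preserves both stalks. It shows that both are acyclic, because pullback to $\{w=0\}$ kills them. This proves the first claim.

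Write $k=\beta+Du$ with $\beta\in\SSS$ and $u\in\AAA$. Then $Lk=D(d^c\rho\wedge\beta+Lu)$ is harmonic and exact in $\AAA$, so $Lk=0$. Also $[k]=[\beta]$ lies in $\Hm^n$. Conversely, if $\beta\in\SSS$ is any $D$-closed $n$-form, then $\Pi\beta\in K$ and $[\Pi\beta]=[\beta]$. So $K$ maps onto $\Hm^n$.

Finally, exchanging $D$ and $D^c$ in the first claim gives a $D^c$-closed form $\beta'\in\SSS$ with $k-\beta'\in D^c\AAA$. By \eqref{stokes}, $Q(k,\beta')=Q(k,k)=\|k\|^2$. Hence $[k]\neq0$ if $k\neq0$.
\end{proof}

\section{Deformation of the Metric}\label{sec:def}

Fix an admissible metric $\omega=dd^c\Phi(\varphi)$. In this section we turn a ground state into a harmonic form for a metric built from $\rho$. There are two parameters, a small number $\ep\in(0,1/4)$ and a large number $R\geq R(\ep)$. The constants $C$, and those implied by $\lesssim$ and $O(\cdot)$, are independent of both.

\subsection{Two Metrics on a Pseudoconvex Domain}

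After multiplying $\rho$ by a constant, we have $2\varphi\leq\rho\leq A\varphi$ for some $A\geq2$. Put
\[ t=\rho-3AR,\qquad a_0=4AR. \]
Let $\tau$ be a regularized maximum of $\varphi$ and $t$. It is smooth and strictly plurisubharmonic, it lies between $\max(\varphi,t)$ and $\max(\varphi,t)+1$, and it equals $\max(\varphi,t)$ where $|\varphi-t|\geq2$. Then
\[ \tau=\varphi\ \text{ on }\{\varphi\leq2R\},\qquad\tau=t\ \text{ on }\{\tau\geq a_0\}. \]
For the second statement, note that $\rho\geq6AR+4$ implies $t\geq\varphi+2$, while $\rho<6AR+4$ implies $\tau<3AR+5\leq a_0$. By Definition \ref{adm}, there is a constant $C_1$ such that
\begin{equation}\label{poly}
e^{-C_1R}\,\ob\leq dd^c\tau\leq e^{C_1R}\,\ob,\qquad|d\tau|_{\ob}+|dt|_{\ob}\leq e^{C_1R}\qquad\text{on }\{\tau\leq a_0\}.
\end{equation}

Let $M>4A$ be a large constant, to be fixed in Lemma \ref{distort}, and set
\[ a=MR,\qquad b=4a,\qquad x=\frac{t-a}a,\qquad B=\{\tau<b\}=\{x<3\}. \]
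On $B$ we have $t\geq-a$ and $\rho\leq5a$. We define two K\"ahler forms on $B$,
\[ \omega_0=dd^c\Psi_0(\tau),\qquad\omega_1=dd^c\Psi_1(t). \]
They have a common outer part:
\[ \Psi_0'=\frac{x^4}{3-x}\ \text{ for }x\geq\frac1a,\qquad\Psi_1'=\frac{x^4}{3-x}\ \text{ for }x\geq\ep. \]
In these ranges the functions $\ka_i=\Psi_i''/\Psi_i'$ and the length scales $\ell_i$ are given by
\begin{equation}\label{outer}
\ka_i=\frac4{ax}+\frac1{b-t},\qquad\ell_i^2=3ax^3(4-x).
\end{equation}
We continue $\Psi_0$ and $\Psi_1$ inwards by extending $\ka_0$ and $\ka_1$ smoothly, subject to \eqref{kappa} and
\begin{itemize}
\item $\ka_0=\Phi''/\Phi'$ on $[1,2R]$, \ $\ka_0\leq C$ on $[1,a_0]$, \ and $1\leq\ka_0\leq5$ on $[a_0,a+1]$;
\item $\ka_1\leq5/(\ep a)$ for $x\leq\ep$.
\end{itemize}
For large $M$ this is possible by condition 3 of Definition \ref{adm}, with $C$ independent of $M$. We take $R$ so large that $\ep a\geq5$.

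Both metrics satisfy the hypotheses of Corollary \ref{green}, and they agree on $\{x\geq\ep\}$. On $\{\varphi\leq2R\}$, $\omega_0$ is a constant multiple of $\omega$. Finally, both lie between $e^{-CR}\,\ob$ and $e^{CR}\,\ob$ on $\{x\leq2\}$.

For an $n$-form $u$, the density $|u|^2dvol$ depends only on the conformal class of the metric. Let $\mu_i(u)$ be this density for $\omega_i$. At a point where $dt\neq0$, take an $\ob$-orthonormal coframe containing $dt/|dt|$ and $d^ct/|dt|$. Write $u=u^{(0)}+u^{(1)}+u^{(2)}$, where $u^{(j)}$ contains $j$ of these two covectors. The density of $u$ for the metric $\ob+\ka\,dt\wedge d^ct$ is
\begin{equation}\label{dens}
\big(q|u^{(0)}|^2+|u^{(1)}|^2+q^{-1}|u^{(2)}|^2\big)\,dvol,\qquad q=1+\ka|dt|^2,
\end{equation}
where the norms and the volume are those of $\ob$. This formula computes $\mu_1$ everywhere, and it computes $\mu_0$ on $\{\tau\geq a_0\}$.

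\begin{lem}\label{distort}
If $M$ is large enough, then $\ell_0^2\,\mu_0(u)\lesssim a\ep^2\mu_1(u)$ on $\{x\leq\ep\}$ for every $n$-form $u$.
\end{lem}
\begin{proof}
On $\{\tau\geq a_0\}$, \eqref{dens} gives $\mu_0\leq\max(\ka_0/\ka_1,\ka_1/\ka_0)\,\mu_1$. For $x\leq\ep$ we have $1/(5a)\leq\ka_1\leq5/(\ep a)$. We consider three regions.

If $1/a\leq x\leq\ep$, then $\mu_0\lesssim x^{-1}\mu_1$ and $\ell_0^2\lesssim ax^3$, by \eqref{outer}. The product of the factors is at most $Ca\ep^2$.

If $a_0\leq\tau\leq a+1$, then $\mu_0\lesssim a\mu_1$ and $\Psi_0'\lesssim a^{-4}$, so $\ell_0^2\lesssim a^{-2}$. The product is at most $C/a\leq Ca\ep^2$.

If $\tau\leq a_0$, then \eqref{poly} gives $\mu_0\leq e^{C_2R}\mu_1$ with $C_2$ independent of $M$. Since $\ka_0\geq1$ on $[a_0,a]$, we have $\ell_0^2\lesssim a^2e^{-(M-4A)R}$. It suffices to take $M\geq4A+C_2+1$.
\end{proof}

\subsection{Transplanting a Ground State}

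Let $\alpha\in\HH^n(X,f)$ have norm $1$, and let $m$ be its $L^2$ norm on $\{\varphi\geq R\}$. Thus $m\to0$ as $R\to\infty$. We write $o(1)$ for a quantity which tends to zero as $R\to\infty$, uniformly in $\ep$. Subscripts $0$ and $1$ refer to $\omega_0$ and $\omega_1$.

\begin{prop}\label{transplant}
There is an $L^2$ harmonic $n$-form $\sigma$ on $(B,\omega_1)$ such that
\[ \|\sigma\|_1=1+O(m),\qquad\|\sigma\|_{L^2(\{x\geq1\})}\lesssim m+\ep, \]
and $Q(\chi(x)\sigma,\beta)=Q(\alpha,\beta)+o(1)$ for each $D^c$-closed Schwartz $n$-form $\beta$.
\end{prop}
\begin{proof}
\emph{Step 1: from $\omega$ to $\omega_0$.} Let $\sigma_0=\Pi_0(\chi_R\alpha)$. On the support of $\chi_R$, the form $\alpha$ is harmonic for $\omega_0$, with the same density as for $\omega$. By Lemma \ref{hardy}, $\ell_0|d\chi_R|_0\lesssim b/R=4M$. So Corollary \ref{green} gives
\begin{equation}\label{step1}
\|\sigma_0-\chi_R\alpha\|_0\lesssim m.
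\end{equation}

\emph{Step 2: from $\omega_0$ to $\omega_1$.} The two metrics are quasi-isometric, so they have the same $L^2$ forms. Let $\sigma=\Pi_1\sigma_0$ and $w=\sigma-\sigma_0$. Since $\sigma_0$ is closed for both $D$ and $D^c$, the form $w$ lies in $\overline{D\Omega_c}\cap\overline{D^c\Omega_c}$. By \eqref{stokes}, $Q(w,\sigma_0)=Q(w,\sigma)=0$. Each of $\sigma_0$ and $\sigma$ is primitive for its own metric. Hence
\[ \|\sigma\|_1^2=Q(\sigma,\sigma)=Q(\sigma_0,\sigma_0)=\|\sigma_0\|_0^2, \]
which with \eqref{step1} gives the first estimate.

\emph{Step 3: the correction is small near the boundary.} In this step all operators and norms are those of $\omega_0$. Let $v=G\Lambda w$, a form of degree $n-2$. We claim that
\begin{equation}\label{w}
w=-DD^cv.
\end{equation}
For $u\in\Omega_c$ we have
\[ \|DD^cu\|^2\leq(\Box D^cu,D^cu)=(\Box u,D^{c*}D^cu)\leq\|\Box u\|^2. \]
By essential self-adjointness, $DD^cv$ therefore lies in $\overline{D\Omega_c}$. By \eqref{star}, $\Box w=-DD^c\Lambda w=-\Box DD^cv$. So $w+DD^cv$ is a harmonic element of $\overline{D\Omega_c}$, and \eqref{w} follows.

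Now $\Lambda w=\Lambda\sigma$, and this vanishes on $\{x\geq\ep\}$, where the two metrics agree. Corollary \ref{green} and Lemma \ref{distort} give
\begin{equation}\label{v}
\|D^cv\|\leq\|\DD v\|\leq2\|\ell_0\Lambda\sigma\|\lesssim\ep\sqrt a.
\end{equation}
Let $\eta=1-\chi(2x)$. It vanishes for $x\leq1/2$ and equals $1$ for $x\geq1$. By Lemma \ref{hardy} and \eqref{outer}, $|d\eta|\lesssim a^{-1/2}$. On the support of $\eta$ we have $D^*w=0$, so $(D(\eta^2D^cv),w)=0$ by completeness. With \eqref{w} this says
\[ \|\eta w\|^2=2(d\eta\wedge D^cv,\eta w). \]
Hence $\|\eta w\|\lesssim\ep$ by \eqref{v}. Since $\chi_R\alpha$ vanishes on $\{x\geq1\}$, \eqref{step1} now gives the second estimate.

\emph{Step 4: the pairing with $\beta$.} On $\{\varphi\geq R\}$ the form $\beta$ is $O(e^{-jR})$ for every $j$, whereas on $\{x\leq2\}$ our metrics differ from $\ob$ by factors at most $e^{CR}$. Therefore $Q(\sigma,(\chi(x)-\chi_R)\beta)=o(1)$. For the same reason, \eqref{stokes}, \eqref{w} and \eqref{v} give
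\[ |Q(w,\chi_R\beta)|\leq\|D^cv\|_0\,\|d^c\chi_R\wedge\beta\|_0=o(1). \]
Finally $\|\chi_R\beta\|_0\leq\|\beta\|_\omega$, so $Q(\sigma_0,\chi_R\beta)=Q(\alpha,\beta)+o(1)$ by \eqref{step1}.
\end{proof}

\section{$L^2$ Hodge Theorem for Witten Laplacian}

We now regard $\xi=\chi(x)\sigma$ as an element of $\AAA$ and project it onto $\overline\HH$. In this section $\Pi,G,\Lambda$ and all norms refer to $(\Xb,\ob)$, except that $\mu=\mu_1(\sigma)$. We put
\[ \nu^2=\int_{\{x\geq1\}}\mu,\qquad\text{so that }\nu\lesssim m+\ep. \]

The form $\xi$ need not be bounded in $L^2(\Xb)$ as $R\to\infty$, so we measure it in a weaker norm. Let
\[ W=\sum_j\frac1{|s_j|^2t_j^2},\qquad\wn u^2=\int_{\Xb}\frac{|u|^2}W\,dvol. \]
The logarithmic Hardy inequality on a disc gives $\|W^{1/2}u\|\lesssim\|u\|_{H^1}$. By Proposition \ref{cpt},
\[ \|Gu\|_{H^1}^2\lesssim(u,Gu)\leq\wn u\,\|W^{1/2}Gu\|, \]
and therefore
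\begin{equation}\label{Gest}
\|W^{1/2}Gu\|+\|Gu\|_{H^1}\lesssim\wn u\qquad(u\in\AAA).
\end{equation}

\begin{lem}\label{xi}
We have
\[ \wn\xi\lesssim(a/\ep)^{1/2},\qquad\wn{D\xi}+\wn{D^c\xi}\lesssim\nu,\qquad\wn{DD^c\xi}\lesssim a^{-1/2}\nu. \]
\end{lem}
\begin{proof}
We have $W\gtrsim1$ and $|dt_j|\lesssim|s_j|^{-1}\leq t_jW^{1/2}$. Thus $|dt|^2\lesssim\rho^2W\lesssim a^2W$ on $B$. We use \eqref{dens} with $\ka=\ka_1$.

On $\{x\leq2\}$ we have $\ka_1\lesssim1/(\ep a)$, so $q\lesssim aW/\ep$. Since $|\sigma|^2dvol\leq q\mu$, the first estimate follows.

Next, $D\xi=a^{-1}\chi'(x)\,dt\wedge\sigma$ is supported in $\{1\leq x\leq2\}$. As $dt\wedge\sigma^{(2)}=0$,
\[ |dt\wedge\sigma|^2dvol\leq|dt|^2\mu\lesssim a^2W\mu. \]
This gives the estimate for $D\xi$, and the one for $D^c\xi$ is the same.

Finally $DD^c\xi=dd^c\chi(x)\wedge\sigma$. Since $\sigma$ is $\omega_1$-primitive, $\ob\wedge\sigma=-\ka_1\,dt\wedge d^ct\wedge\sigma$. Hence
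\[ DD^c\xi=\big(a^{-2}\chi''(x)-a^{-1}\ka_1\chi'(x)\big)\,dt\wedge d^ct\wedge\sigma^{(0)}. \]
On $\{1\leq x\leq2\}$, $\ka_1$ is comparable to $1/a$. So
\[ |DD^c\xi|^2dvol\lesssim a^{-4}|dt|^4q^{-1}\mu\leq a^{-4}\ka_1^{-1}|dt|^2\mu\lesssim a^{-1}W\mu.\qedhere \]
\end{proof}

The factors $a^{1/2}$ and $a^{-1/2}$ in this lemma will cancel. This is the reason for making $\ka_1$ of size $1/a$.

\begin{prop}\label{proj}
The form $k=\Pi\xi$ has the following properties.
\begin{enumerate}
\item $|Q(k,k)-Q(\xi,\xi)|\lesssim\ep^{-1/2}\nu$.
\item $|Q(k-\xi,\beta)|\leq C_\beta\,\nu$ for each $D^c$-closed Schwartz $n$-form $\beta$.
\item $\|\Pi_Z(k|_Z)\|\lesssim\nu$ for each horizontal component $Z$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\Sigma k$ is harmonic, $Q(\xi,\xi)-Q(k,k)=Q(\xi-k,\xi)$. Insert \eqref{dec} and integrate by parts with \eqref{stokes}. Up to signs we obtain the four terms
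\[ \int\Lambda GD^c\xi\wedge JD^c\xi,\quad\int\Lambda GD\xi\wedge JD\xi,\quad\int\Lambda G\xi\wedge JDD^c\xi,\quad\int\Lambda GDD^c\xi\wedge J\xi. \]
By \eqref{Gest} and Lemma \ref{xi}, the first two are $O(\nu^2)$. The last two are bounded by $C\wn\xi\wn{DD^c\xi}\lesssim\ep^{-1/2}\nu$. This proves the first statement.

When we pair \eqref{dec} with $\beta$, the $D$-exact terms drop out. The other two terms are bounded by $C\|GD\xi\|\|D\beta\|$ and $C\|GDD^c\xi\|\|\beta\|$. This proves the second statement.

For the third, let $Z=Z_i$ and $y=GDD^c\xi$. Then $\Box y=DD^c\xi$ and $\|y\|_{H^1}\lesssim a^{-1/2}\nu$. The form $\xi$ vanishes near $Z$, and $\Pi_Z$ kills the images of $D$ and $D^c$. So \eqref{dec} gives
\[ \Pi_Z(k|_Z)=\Pi_Z((\Lambda y)|_Z). \]
Let $\gamma$ be one of a fixed basis of harmonic $n$-forms on $Z$. Choose $\tilde\gamma\in\AAA^{n+2}$, depending only on $\gamma$, such that $\langle(\Lambda u)|_Z,\gamma\rangle=\langle u,\tilde\gamma\rangle$ along $Z$ for all $u$. We must estimate the integral over $Z$ of the smooth function $\psi=\langle y,\tilde\gamma\rangle$. The Poincar\'e-Lelong formula gives
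\[ \Big|\int_Z\psi\Big|\lesssim\Big|\int_{\Xb}t_i\,\Delta\psi\Big|+\|\psi\|_{L^1}, \]
where $\Delta$ is the nonnegative scalar Laplacian. The difference $\Box-\nabla^*\nabla$ is a symmetric endomorphism with polynomial growth at $P$, and $\tilde\gamma$ vanishes there to infinite order. Hence
\[ \Delta\psi=\langle\Box y,\tilde\gamma\rangle+O(|y|+|\nabla y|). \]
Since $t_i\in L^2$, we get
\[ \Big|\int_Z\psi\Big|\lesssim\|y\|_{H^1}+\wn{DD^c\xi}\Big(\int_{\{\rho\leq5a\}}Wt_i^2\Big)^{1/2}. \]
In the last integral, the terms of $W$ with $j\neq i$ have finite integral over $\Xb$. The term with $j=i$ contributes $\int_{\{t_i\leq Ca\}}|s_i|^{-2}\lesssim a$. By Lemma \ref{xi} the total is $O(\nu)$.
\end{proof}

\begin{thm}\label{iso}
For each $\alpha\in\HH^n(X,f)$ there is $k\in K$ with $[k]=[\alpha]$ and $\|k\|_{\ob}=\|\alpha\|_\omega$.
\end{thm}
\begin{proof}
We may assume that $\|\alpha\|_\omega=1$. Given $\ep$, choose $R\geq R(\ep)$ with $R\geq1/\ep$ and $m\leq\ep$. Then $\nu\lesssim\ep$. Decompose $\Pi\xi=k'+k''$ with $k'\in K$ and $k''\perp K$. As $\overline\HH$ is finite dimensional, the third statement of Proposition \ref{proj} gives $\|k''\|\lesssim\ep$.

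Since $\sigma$ is $\omega_1$-primitive, Proposition \ref{transplant} gives
\[ Q(\xi,\xi)=\int\chi(x)^2\mu=1+O(\ep). \]
Since $k'$ is primitive, $Q(k',k')=\|k'\|^2$ and $Q(k',k'')=(k',k'')=0$. So the first statement of Proposition \ref{proj} gives
\[ \|k'\|^2=Q(\Pi\xi,\Pi\xi)-Q(k'',k'')=1+O(\ep^{1/2}). \]
The second statement and Proposition \ref{transplant} show that $Q(k',\beta)\to Q(\alpha,\beta)$ as $\ep\to0$, for every $D^c$-closed Schwartz form $\beta$. Any limit point $k$ of the forms $k'$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The vanishing is Proposition \ref{vanish}. By Theorem \ref{iso} and Proposition \ref{K}, the map $\alpha\mapsto[\alpha]$ is injective and takes values in $\Hm^n(X,f)$. If $\beta\in\SSS$ is a $D$-closed $n$-form, its harmonic projection on $X$ differs from $\beta$ by an element of $\overline{D\Omega_c}$, so it has the same class. Hence the map is onto.

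By Theorem \ref{iso} again, the induced inner product is that of $K$. Multiplying $\rho$ by a constant changes neither $K$ nor its inner product. So this inner product does not depend on $\omega$.
\end{proof}

\section{$tt^*$ Geometry of the Ground States}\label{sec:tt}

By Theorem \ref{iso}, the $L^2$ metric can be computed on the compactification, where there is a spectral gap. We now use this to prove Theorem \ref{tt}. In this section forms are complex.

Apply the construction of Section \ref{sec:cpt} to the closure of $X\times S$ in $\mathbb P^N\times S$. After shrinking $S$, generic smoothness gives a smooth projective family $\Xb_u$, $u\in S$. Its boundary has relative normal crossings and supports a relatively ample divisor with positive coefficients, and $F$ extends to a morphism to $\mathbb P^1$. The normal form \eqref{mono} holds with $u$ as a parameter. Using a partition of unity, we lift the vector fields $v$ on $S$ to vector fields $\tilde v$ of the same type, which are tangent to the boundary components and kill $F$ near $P$.

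The flows of the real lifts trivialize the family locally over $S$. They preserve the boundary components, and they preserve $F$ near $P$. In such a trivialization $f_u-f_{u_0}$ is smooth and vanishes near $P$. So the complexes $\AAA$ and $\SSS$ for different $u$ are conjugate, and the same holds on the horizontal components. This defines the flat Gauss-Manin connections. Restriction maps and pairings are flat. Hence $K$ is a flat subbundle of the cohomology of $\AAA$, and $K\cong\Hm^n$ as flat bundles.

In the trivialization, the quadratic forms of $\Box_{f_u}$ have a common domain and depend smoothly on $u$, and their kernels have constant dimension. So $\Pi$ depends smoothly on $u$. Differentiating $\Box k=0$ in $u$ and applying the estimates in the proof of Proposition \ref{cpt}, we see that a smooth section $k$ of $\overline\HH^n$ extends to a smooth form $\tilde k$ on the total space which vanishes to infinite order along $P$. In particular the metric on $K$ is smooth. By Cartan's formula the connection is
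\begin{equation}\label{gm}
\nabla_vk=\Pi\big((\iota_{\tilde v}\,d_F\tilde k)|_{\Xb_u}\big).
\end{equation}
All of this applies equally to $F/\zeta$ for $|\zeta|=1$.

Let $U_\zeta$ act on $(p,q)$-forms by $\zeta^p$. It is unitary, and
\[ U_\zeta\,d_{F/\zeta}\,U_\zeta^{-1}=D''+\zeta D',\qquad D''=\bar\partial+\tfrac12dF\wedge,\quad D'=\partial+\tfrac12d\bar F\wedge. \]
On a fiber,
\[ D''+\zeta D'=\tfrac12(1+\zeta)D+\tfrac i2(\zeta-1)D^c. \]
The K\"ahler identities show that $D$ anticommutes with $D^{c*}$, so the Laplacian of this operator is $\Box_{f_u}$. Thus $U_\zeta$ carries the harmonic forms, the harmonic projection and the space $K$ of $f_u/\zeta$ to those of $f_u$.

Transporting the Gauss-Manin connection of $F/\zeta$ by $U_\zeta$, we get a flat connection $\nabla^{(\zeta)}$ on $K$, with $\nabla^{(1)}=\nabla$. By \eqref{gm},
\[ \nabla^{(\zeta)}_vk=\begin{cases}\Pi\,\iota_{\tilde v}(D'+\zeta^{-1}D'')\tilde k,&v\text{ of type }(1,0),\\ \Pi\,\iota_{\tilde v}(D''+\zeta D')\tilde k,&v\text{ of type }(0,1).\end{cases} \]
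So $\nabla^{(\zeta)}=\nabla^0+\zeta^{-1}\theta+\zeta\theta'$, where $\nabla^0$ is a connection on $K$, and $\theta$ and $\theta'$ are endomorphism-valued forms of types $(1,0)$ and $(0,1)$.

It remains to bring in the metric. The elements of $K$ are primitive, and $JU_\zeta^{-1}=i^{-n}U_{-\zeta}^{-1}$ on $n$-forms. Hence, with a constant $c_n$ depending only on $n$,
\[ (k,k')=c_n\int_{\Xb_u}U_\zeta^{-1}k\wedge\overline{U_{-\zeta}^{-1}k'}. \]
The right side is the flat pairing between the cohomologies of $f_u/\zeta$ and $-f_u/\zeta$. Therefore
\[ d(k,k')=(\nabla^{(\zeta)}k,k')+(k,\nabla^{(-\zeta)}k')\qquad(|\zeta|=1). \]
Comparing powers of $\zeta$ shows that $\nabla^0$ is unitary and that $\theta'=\theta^*$. The curvature of $\nabla^{(\zeta)}$ is a Laurent polynomial in $\zeta$ which vanishes on the unit circle, so it vanishes for all $\zeta\in\C^*$. By Theorem \ref{iso}, the metric of $K$ is the $L^2$ metric of the ground states on $X$. This proves Theorem \ref{tt}. \qed

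\section{Examples From Polynomial Superpotentials}\label{sec:ex}

In this section $X=\C^n$ with its flat metric. For a polynomial which is tame in the sense of \cite{DY2}, the index theorem of that paper says that the number of ground states is
\begin{equation}\label{bulk}
\frac1{\pi^n}\int_{\C^n}e^{-|\partial f|^2}|\det\partial^2f|^2\,dvol.
\end{equation}
For an arbitrary polynomial, a change of variables shows that \eqref{bulk} is the degree of the gradient map $\partial f:\C^n\to\C^n$. Its difference from the true count is a contribution from infinity, analogous to the defect term of \cite{SS}. Corollary \ref{cor:index} determines this contribution.

Suppose first that $f$ is homogeneous. The set $\{h\geq c\}$ retracts onto a Milnor fiber, so $H_n(\C^n,\{h\geq c\})\cong\widetilde H_{n-1}(f^{-1}(1))$. The relative classes are represented by cones, and the intersection number of two cones is the linking number of their links in $S^{2n-1}$. This gives the following.

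\begin{cor}
For a nonconstant homogeneous polynomial with arbitrary singularities, the number of ground states is the rank of the Seifert form on $\widetilde H_{n-1}(f^{-1}(1))$.
\end{cor}

For an isolated singularity the Seifert form is unimodular, and we recover the Milnor number, in agreement with \cite{FF,DY2}. In general the Seifert form can be degenerate.

\begin{cor}
For $n\geq3$, the superpotential $z_1\cdots z_n$ has no $L^2$ ground state.
\end{cor}
\begin{proof}
The nonzero fibers are copies of $(\C^*)^{n-1}$, so both homology groups in Corollary \ref{cor:index} have rank one. They are generated by the relative cycles
\[ \{|z_1|=\dots=|z_n|,\ f\geq0\},\qquad\{|z_1|^2-1=|z_2|^2=\dots=|z_n|^2,\ f\leq0\}. \]
The second is a cycle because $n\geq3$: its part over $f=0$ is a circle. The two cycles are disjoint, so the pairing vanishes.
\end{proof}

In this example $H^n(\C^n,f)$ is one dimensional and \eqref{bulk} equals $n-1$. Neither number counts the ground states. Our last example is Broughton's polynomial \cite{Br}.

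\begin{cor}
The polynomial $f=z_1+z_1^2z_2$ has no critical point, but $\Box_{Tf}$ has exactly one $L^2$ ground state for every $T>0$.
\end{cor}
\begin{proof}
The gradient $(1+2z_1z_2,z_1^2)$ never vanishes. The nonzero fibers are copies of $\C^*$, so both homology groups have rank one. On the surface $\Gamma_\pm=\{z_2=\pm\bar z_1^{\,2}\}$ we have $f=z_1\pm|z_1|^4$. Hence $\Gamma_\pm$ is a cycle relative to $\{\pm h\geq c\}$. The two surfaces meet only at the origin, with intersection number $\pm2$. So the pairing has rank one.
\end{proof}

Here \eqref{bulk} equals $2$. The ground state is supported by no classical vacuum, so localization at critical points cannot detect it.

\end{document}
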